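\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{fujitaconjecture}{Fujita's conjecture}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
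\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bs}{\mathbf s}
\newcommand{\Q}{\mathbb Q}

\title[Two tangent directions]{Adjoint systems separate two tangent directions for $m\geq n+4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an ample Cartier divisor $L$ on a smooth complex projective variety $X$ of dimension $n\geq2$, and for every integer $m\geq n+4$, we show that $|K_X+mL|$ defines a morphism whose differential has rank at least two at every point. The bound cannot be lowered below $n+2$. The proof cuts down log canonical centers with ideals built from bases of sections. Its main point is that vanishing acquired beyond the log canonical threshold is not lost when a center is replaced by a smaller one.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are defined over $\mathbb C$.

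Once a linear system is known to define a morphism, one wants to know how close that morphism is to an embedding. For adjoint linear systems, Fujita predicted uniform answers to both problems.

\begin{fujitaconjecture}[\cite{Fuj87}]
If $L$ is an ample Cartier divisor on a smooth projective variety $X$ of dimension $n$, then $K_X+mL$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$.
\end{fujitaconjecture}

For global generation, the quadratic bounds of Angehrn--Siu \cite{AS95} and Helmke \cite{Hel97} were lowered by Heier \cite{Hei02} and by Ghidelli--Lacini \cite{GL24}. Han \cite[Theorem~1.1]{Han26} obtained the linear bound $m\geq\lceil C_0n\rceil$ with $C_0=1.776\ldots$, and the sharp bound $n+1$ is the main result of the recent preprint \cite{OAI26}.

Much less is known about tangent vectors. Reider \cite{Rei88} proved the whole conjecture for surfaces. In arbitrary dimension, the method of \cite{AS95} separates distinct points but not tangent vectors. The very ampleness theorems of Demailly \cite{Dem96} and Siu \cite{Siu96} concern $2K_X+mL$, with $m$ exponential in $n$.

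We strengthen global generation of $K_X+mL$ to a statement about first derivatives, with a bound that differs from the conjectured one by an absolute constant.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n\geq2$, let $L$ be an ample Cartier divisor, and let $N$ be a nef Cartier divisor. For every integer $m\geq n+4$, the divisor $K_X+mL+N$ is globally generated, and the differential of the morphism it defines has rank at least two at every point of $X$.
\end{theorem}

\begin{corollary}\label{cor:pluri}
Let $X$ be a smooth projective variety of dimension $n\geq2$. The conclusion of Theorem~\ref{thm:main} holds for $mK_X$ if $K_X$ is ample and $m\geq n+5$, and for $-mK_X$ if $-K_X$ is ample and $m\geq n+3$.
\end{corollary}

The new assertion in Theorem~\ref{thm:main} is the one on the rank. The proof also gives global generation, and uses no result of \cite{Han26} or \cite{OAI26}. For $n\geq4$ one has $n+4\leq\lceil C_0n\rceil$, so the stronger conclusion holds in the whole range of Han's theorem. The example $(\mathbb P^n,\cO(1))$ shows that $m\geq n+2$ is necessary. We fall short of the very ampleness conjecture in two ways: it predicts rank $n$ instead of two, and the bound $n+2$ instead of $n+4$.

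\medskip

We now describe the proof. Fix a closed point $x\in X$. To obtain two tangent directions from a vanishing theorem, we need a multiplier ideal whose zero scheme has embedding dimension at least two at $x$. We also need this scheme to have small dimension, so that sections can be constructed on it. The following result shows that the two requirements can be met together.

\begin{theorem}\label{thm:divisor}
Let $L$ be an ample Cartier divisor on a smooth projective variety $X$ of dimension $n$, let $x\in X$ be a closed point, and let $2\leq r\leq n$ be an integer. For every rational number $t>n+2+\frac1r$, there is an effective $\Q$-divisor $\Delta\sim_\Q tL$ such that the subscheme defined by $\cJ(X,\Delta)$ has dimension less than $r$ and embedding dimension at least $r$ at $x$.
\end{theorem}

We construct log canonical centers $X=Z_0\supseteq Z_1\supseteq\cdots$ through $x$. On $Z_i$ we add, with a coefficient $t_i$, the average of the zero schemes of a basis of sections of a large multiple of $L$. The bases are not fixed: we keep all those for which the centers already found remain centers. Let $Z$ be the last center and $d:=\dim Z$. We measure progress by a number $b$, the deficit. It is the exponent of $\m_z$ that is still needed, at a general point $z\in Z$, to put the multiplier ideal inside $\m_z^2+I_Z$.

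There are two estimates for $b$. First, a Brunn--Minkowski argument shows that the bases can be chosen to vanish along $Z$ to order almost $d\sum_it_i/(\dim Z_i+1)$ at $z$. This brings $b$ down to about $1$ at a total cost of about $n+1$. Second, the deficit does not increase when $Z$ is replaced by a smaller center (Lemma~\ref{lem:rules}(3)). The last unit of deficit is therefore paid for only once, and it costs about $1+1/d$. For Theorem~\ref{thm:main}, slightly more than one further copy of $L$ is spent on the curves that remain in the non-klt locus.

Several ingredients come from earlier work. Specializing from a general point of a center is the method of Angehrn--Siu \cite{AS95}. The deficit is modeled on Helmke's local discrepancy \cite{Hel97}, which is also used in \cite{GL24,Han26}. Averages over bases were introduced by Fujita--Odaka \cite{FO18}. Their refinement along flags, using bases adapted to two filtrations, is due to Abban--Zhuang \cite{AZ22}, and Xu--Zhuang \cite{XZ21} used the summation formula to combine two filtrations. As far as we know, bases of sections and estimates for their mean order of vanishing along a center also underlie \cite{OAI26}. We claim no priority for the idea of the first estimate.

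\section{Preliminaries}

We use the terminology of \cite{Kol13} for pairs and of \cite{Laz04} for multiplier ideals. From now on, $X$ is a smooth projective variety of dimension $n\geq2$, $L$ is an ample Cartier divisor, and $x\in X$ is a closed point. Subvarieties are closed and integral, and $I_Z$ is the ideal sheaf of $Z$.

\subsection{Ideals and their singularities}

A \emph{divisorial valuation} $v$ is a positive integer multiple of $\ord_E$, where $E$ is a prime divisor over $X$. We write $A(v)$ for its log discrepancy on $X$.

A \emph{$\Q$-ideal} is a formal product $\fd=\prod_j\fa_j^{c_j}$ of nonzero ideals with exponents $c_j\in\Q_{\geq0}$. It has \emph{degree at most $t$} if it can be written as $\fa^{1/q}$, with $qt\in\mathbb Z$ and $\fa\otimes\cO_X(qtL)$ globally generated. Its multiplier ideal $\cJ(\fd)$ consists locally of the functions $f$ with $v(f)>v(\fd)-A(v)$ for all divisorial $v$. We set
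\[
\cJ^-(\fd):=\cJ(\fd^{1-\varepsilon}),\qquad 0<\varepsilon\ll1.
\]
If $v(\fd)\geq A(v)$, then $v$ is a \emph{non-klt place} of $\fd$, and its center on $X$ is a \emph{non-klt center}.

\begin{definition}
A set $\cC$ of positive-dimensional subvarieties through $x$ is \emph{upward closed} if $X\in\cC$ and every subvariety containing a member of $\cC$ belongs to $\cC$. We say that $\fd$ is \emph{lc along $\cC$} if $v(\fd)\leq A(v)$ for every divisorial $v$ with center in $\cC$.
\end{definition}

Since $\cC$ is upward closed, it suffices to test this condition on the divisors of one log resolution. If it holds, then $\fd^{1-\varepsilon}$ has no non-klt center in $\cC$, and $\cJ^-(\fd)\not\subseteq I_Z$ for every $Z\in\cC$.

\subsection{Two properties of multiplier ideals}

The summation formula \cite{Tak06}, in the form given in \cite{JM08}, states that for nonzero ideals $\fa,\fc$ and a $\Q$-ideal $\fb$,
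\[
\cJ\bigl(\fb\,(\fa+\fc)^c\bigr)=\sum_{0\leq\lambda\leq c}\cJ(\fb\,\fa^{c-\lambda}\fc^\lambda).
\]
For rational $c$, it is enough to sum over rational $\lambda$.

\begin{lemma}\label{lem:sum}
Let $v$ be a non-klt place of $\fd=\fb\prod_j\fa_j^{c_j}$ with center $Z$. Let $\fc_j$ be nonzero ideals with $v(\fc_j)>v(\fa_j)$. Then
\[
\cJ^-\Bigl(\fb\prod_j(\fa_j+\fc_j)^{c_j}\Bigr)\subseteq\cJ^-(\fd)+I_Z.
\]
\end{lemma}

\begin{proof}
We may assume that all $c_j>0$. For small $\varepsilon$, the left-hand side is a sum of ideals
\[
\cJ\Bigl(\fb^{1-\varepsilon}\prod_j\fa_j^{(1-\varepsilon)c_j-\lambda_j}\fc_j^{\lambda_j}\Bigr).
\]
The value of $v$ on the $\Q$-ideal in parentheses is at least $(1-\varepsilon)A(v)+\sum_j\lambda_j$. If $\sum_j\lambda_j\geq\varepsilon A(v)$, the summand therefore lies in $I_Z$. Otherwise it lies in $\cJ(\fd^{1-c\varepsilon})$, where $c:=1+A(v)/\min_jc_j$. This ideal is $\cJ^-(\fd)$ when $\varepsilon$ is small.
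\end{proof}

For a closed point $z$ and a subspace $\Pi\subseteq T_zX$, set $I_{z,\Pi}:=\{f\in\m_z\mid df|_\Pi=0\}$. If $z$ is a smooth point of $Z$, then $I_{z,T_zZ}=\m_z^2+I_Z$.

\begin{lemma}\label{lem:closed}
Let $S$ be a variety, and let $\fa$ be an ideal on $X\times S$ whose restrictions $\fa_p$ to the fibers are nonzero. Let $p\mapsto(z_p,\Pi_p)$ be a morphism from $S$ to the Grassmann bundle $\operatorname{Gr}_d(T_X)$, and let $c\in\Q_{>0}$. Then
\[
\Omega:=\{p\in S\mid\cJ^-(\fa_p^c)\subseteq I_{z_p,\Pi_p}\}
\]
is closed.
\end{lemma}

\begin{proof}
There is a finite stratification of $S$ with a simultaneous log resolution over each stratum. Hence one $c'<c$ satisfies $\cJ^-(\fa_p^c)=\cJ(\fa_p^{c'})$ for all $p$. After pulling back to a resolution of a component of $\overline\Omega$, we may assume that $S$ is smooth and that $\Omega$ is dense.

Let $\cJ:=\cJ(X\times S,\fa^{c'})$. By the restriction and generic restriction theorems \cite[Theorems~9.5.1 and~9.5.35]{Laz04}, one has $\cJ(\fa_p^{c'})\subseteq\cJ\cO_{X\times p}$ for all $p$, with equality for general $p$. The spaces $\cO_X/I_{z_p,\Pi_p}$ form a vector bundle on $S$, so the condition $\cJ\cO_{X\times p}\subseteq I_{z_p,\Pi_p}$ is closed. It holds on a dense set, hence everywhere.
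\end{proof}

\subsection{Filtrations}

A basis of a finite-dimensional vector space is \emph{adapted} to a filtration if every step of the filtration is spanned by part of the basis. By a \emph{flag} we mean a complete flag. We use two facts from linear algebra. Any two filtrations have a common adapted basis. If a filtration is induced by a valuation $\nu$ with values in a totally ordered group, then its adapted bases maximize $\sum_j\nu(s_j)$ among all bases $(s_j)$.

\section{The mean order of vanishing}

Fix an embedding of $X$ by a very ample multiple $p_0L$. For a subvariety $W$, let $R_k(W)\subseteq H^0(W,kp_0L)$ be the part of degree $k$ of its homogeneous coordinate ring.

Let $Z\subseteq W$ be a subvariety of dimension $d\geq1$. Choose a smooth point $z$ of $Z$ and local coordinates on $Z$ at $z$. Order $\mathbb N^d$ first by total degree $|\alpha|$ and then lexicographically. For $0\neq g\in\cO_{Z,z}$, let $\alpha(g)$ be the least exponent in the expansion of $g$.

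\begin{definition}
An \emph{exponent function} on $W$ at $(Z,z)$ is a map $\omega\colon\cO_{W,z}\setminus\{0\}\to\mathbb Z^a\times\mathbb N^d$, for some $a\geq0$, which is a valuation for some total group order on $\mathbb Z^{a+d}$ and satisfies the following conditions.
\begin{enumerate}
\item It takes exactly $\dim V$ values on every finite-dimensional subspace $V$.
\item If $g|_Z\neq0$, then $\omega(g)=(0,\alpha(g|_Z))$.
\end{enumerate}
\end{definition}

Units have value zero, so $\omega$ is defined on nonzero sections of line bundles. In the next estimate it is essential that $k$ does not depend on $Z$.

\begin{proposition}\label{prop:mean}
Let $W$ be a subvariety of dimension $e\geq1$, and let $0<\kappa<1$. There are arbitrarily large integers $k$ such that, for every $(Z,z)$ as above and every exponent function $\omega$ on $W$ at $(Z,z)$,
\[
\frac{1}{kp_0\dim R_k(W)}\sum_{(\theta,\alpha)\in\omega(R_k(W)\setminus\{0\})}|\alpha|\;\geq\;\kappa\,\frac{\dim Z}{e+1}.
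\]
\end{proposition}

\begin{proof}
Set $d:=\dim Z$, $N_k:=\dim R_k(W)$, and $\Lambda_k:=\alpha(R_k(Z)\setminus\{0\})$. The degree of $Z$ is at least $\delta:=p_0^d$. Hence, for general linear forms $x_0,\ldots,x_{d+1}$, the monomials in these forms of degree less than $\delta$ in $x_{d+1}$ are linearly independent on $Z$. It follows that
\[
|\Lambda_k|=\dim R_k(Z)\geq\delta(k-\delta)^d/d!\qquad(k\geq\delta).
\]
Moreover, $\Lambda_1$ contains $0$ and the standard basis vectors, so $\Lambda_d\supseteq\{0,1\}^d$. Fix an integer $p>n+p_0^n$, and set $c:=p_0(p-n-p_0^n)$. Then $(d!\,|\Lambda_{p-d}|)^{1/d}\geq c$.

For $\theta\in\mathbb Z^a$, set
\[
\Gamma_{k,\theta}:=\{\alpha\mid(\theta,\alpha)\in\omega(R_k(W)\setminus\{0\})\},
\qquad
\rho_{k,\theta}:=(d!\,|\Gamma_{k,\theta}|)^{1/d}.
\]
Multiplication by sections that are nonzero on $Z$ gives
\[
\Gamma_{k+p,\theta}\supseteq\Gamma_{k,\theta}+\Lambda_{p-d}+\{0,1\}^d.
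\]
If $\Gamma_{k,\theta}\neq\emptyset$, the Brunn--Minkowski inequality for $\Gamma_{k,\theta}+[0,1]^d$ and $\Lambda_{p-d}+[0,1]^d$ (cf. \cite{GT06}) shows that $\rho_{k+p,\theta}\geq\rho_{k,\theta}+c$. Since $\sum_\theta\rho_{k,\theta}^d=d!\,N_k$, we obtain
\begin{equation}\label{eq:growth}
\sum_\theta\rho_{k+p,\theta}^{d+1}\geq\sum_\theta\rho_{k,\theta}^{d+1}+(d+1)!\,cN_k.
\end{equation}

Among the subsets of $\mathbb R_{\geq0}^d$ of volume $\rho^d/d!$, the integral of $|u|:=u_1+\cdots+u_d$ is smallest on the simplex $\{|u|\leq\rho\}$. Therefore
\[
\sum_{\alpha\in\Gamma_{k,\theta}}\Bigl(|\alpha|+\frac d2\Bigr)
=\int_{\Gamma_{k,\theta}+[0,1]^d}|u|\,du\geq\frac{d\,\rho_{k,\theta}^{d+1}}{(d+1)!}.
\]
Take $k=jp$, sum over $\theta$, and iterate \eqref{eq:growth}. The left-hand side of the inequality in the proposition is then at least
\[
d\left(\frac{c}{pp_0}\cdot\frac{\sum_{i=0}^{j-1}N_{ip}}{jN_{jp}}-\frac1{2jpp_0}\right).
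\]
The expression in parentheses does not depend on $Z$, $z$, or $\omega$. It tends to $\frac{c}{pp_0(e+1)}$ as $j\to\infty$, because $N_k$ is eventually a polynomial of degree $e$. Choose $p$ with $c>\kappa pp_0$, and then take $j$ large.
\end{proof}

\section{Cutting down centers with bases}

In this section we fix an upward closed set $\cC$ and rational numbers $0<\kappa<1<\tau$.

For each positive-dimensional subvariety $W$, choose $k$ as in Proposition~\ref{prop:mean}, so large that $I_W\otimes\cO_X(kp_0L)$ is globally generated. Set $R_W:=R_k(W)$ and $q_W:=kp_0$. For a nonzero section $s$ on $W$, let $\fa(s)\subseteq\cO_X$ be the ideal of its zero scheme in $W$. For a basis $\bs=(s_j)$ of $R_W$, the $\Q$-ideal
\[
\fd_W(\bs):=\prod_j\fa(s_j)^{1/(q_W\dim R_W)}
\]
has degree at most $1$, and its cosupport is a proper closed subset of $W$.

\subsection{Chains}

\begin{definition}
A \emph{chain} $\cS$ consists of members $X=Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_k$ of $\cC$ and numbers $t_0,\ldots,t_{k-1}\in\Q_{\geq0}$, where $k\geq0$. Its \emph{center} is $Z_k$. We set
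\[
T(\cS):=\sum_{i<k}t_i,\qquad \sigma(\cS):=\kappa\sum_{i<k}\frac{t_i}{\dim Z_i+1}.
\]
A \emph{basis} of $\cS$ is a tuple $\bs=(\bs_i)_{i<k}$ of bases of the spaces $R_{Z_i}$. Filtrations and flags of $\cS$ are defined in the same way. To a basis we attach the $\Q$-ideal
\[
\fd(\bs):=\prod_{i<k}\fd_{Z_i}(\bs_i)^{t_i},
\]
of degree at most $T(\cS)$. The basis is \emph{admissible} if every $Z_i\neq X$ with $i\leq k$ is a non-klt center of $\fd(\bs)$. The chain is \emph{lc} if it has an admissible basis and $\fd(\bs)$ is lc along $\cC$ for every admissible $\bs$.
\end{definition}

\subsection{Standard filtrations}\label{sec:standard}

Let $\cS$ be an lc chain with center $Z$, and let $\bs^0$ be an admissible basis. Then $\fd(\bs^0)$ is log canonical on an affine neighborhood $U$ of the generic point of $Z$. Replacing each ideal by the average of the divisors of many general members, we obtain an lc pair $(U,D)$ with the same lc places as $\fd(\bs^0)|_U$. Let $\pi\colon(U',D')\to(U,D)$ be a dlt modification.

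We use the following consequence of \cite[Theorem~4.40]{Kol13}. If $Y$ is an lc center of $(U',D')$ and $W\subseteq\pi(Y)$ is an lc center of $(U,D)$, then $Y$ contains an lc center with image $W$. Indeed, by that theorem the lc centers which are minimal among those whose image contains $W$ are $\mathbb P^1$-linked, so they all have the same image, namely $W$.

Thus there are strata $U'=Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_k=:Y$ with $\pi(Y_i)=Z_i\cap U$. Near the generic point of $Y$, the variety $U'$ is smooth and $D'=E_1+\cdots+E_l$ has simple normal crossings. We number the components so that $Y_i=E_1\cap\cdots\cap E_{l_i}$ there, where $0=l_0\leq\cdots\leq l_k=l$.

Let $u_j$ be a local equation of $E_j$. For a function $f$, let $\nu(f)\in\mathbb N^l$ be the lexicographically least exponent of $u_1,\ldots,u_l$ in $\pi^*f$. Extend $\nu$ to ideals by taking minima, and to $\Q$-ideals by linearity. The first $l_i$ entries of $\nu(f)$ vanish exactly when $f\notin I_{Z_i}$, and in that case $\nu(f)$ depends only on $f|_{Z_i}$. Hence $\nu$ induces a filtration on each $R_{Z_i}$, and $\nu(\fa(s))=\nu(s)$. A filtration $G$ of $\cS$ obtained in this way is called \emph{standard}.

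For a positive integer $\mu$ and $Z_i\neq X$, let $v_{i,\mu}$ be the monomial valuation with weights $\mu^{l_i},\ldots,\mu$ along $E_1,\ldots,E_{l_i}$. It is divisorial with center $Z_i$. For a fixed $\Q$-ideal and $\mu\gg0$, its value is the scalar product of these weights with the first $l_i$ entries of $\nu$.

\begin{lemma}\label{lem:standard}
Every basis $\bs$ adapted to $G$ satisfies
\begin{equation}\label{eq:lex}
\nu(\fd(\bs))\geq\bigl(A(\ord_{E_1}),\ldots,A(\ord_{E_l})\bigr)
\end{equation}
in the lexicographic order. Consequently each $v_{i,\mu}$ is a non-klt place of $\fd(\bs)$ for $\mu\gg0$, and $\bs$ is admissible.
\end{lemma}

\begin{proof}
The $E_j$ are lc places of $\fd(\bs^0)$, so \eqref{eq:lex} holds for $\bs^0$, even entry by entry. Since $\bs$ is adapted, $\nu(\fd(\bs))\geq\nu(\fd(\bs^0))$. Inequality \eqref{eq:lex} remains true for the first $l_i$ entries, which gives the remaining assertions.
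\end{proof}

\subsection{The deficit}

\begin{definition}\label{def:deficit}
Let $\cS$ be an lc chain with center $Z$, and let $b\in\Q_{\geq0}$. We say that $\cS$ has \emph{deficit at most $b$} if there is a standard filtration $G$ with the following property. For general $z\in Z$, there is a flag $F$ refining $G$ such that every basis $\bs$ adapted to $F$ satisfies
\[
\cJ^-\bigl(\fd(\bs)\,\m_z^b\bigr)\subseteq\m_z^2+I_Z.
\]
\end{definition}

Let $d:=\dim Z$. The Nash blow-up $\widehat Z\subseteq\operatorname{Gr}_d(T_X)$ is the closure of the set of pairs $(z,T_zZ)$ with $z$ a smooth point of $Z$. It maps onto $Z$.

\begin{lemma}\label{lem:nash}
In the situation of Definition~\ref{def:deficit}, for every $(z,\Pi)\in\widehat Z$ there is a flag $F$ refining $G$ such that $\cJ^-(\fd(\bs)\m_z^b)\subseteq I_{z,\Pi}$ for every basis $\bs$ adapted to $F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closed}, the inclusion is a closed condition on $(\bs,z,\Pi)$. The map from ordered bases to flags is smooth, hence universally open. So requiring the inclusion for all bases adapted to $F$ is a closed condition on $(F,z,\Pi)$. The flags refining $G$ form a projective variety. Thus the pairs $(z,\Pi)$ for which $F$ exists form a closed set, and this set contains a dense subset of $\widehat Z$.
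\end{proof}

Let $\cS$ be a chain with center $Z=Z_k$. For $t\in\Q_{\geq0}$, let $\cS[t]$ be the chain obtained by appending $t_k:=t$ and $Z_{k+1}:=Z$. The new factor is trivial at the generic point of every $Z_i$. Hence an admissible basis of $\cS[t]$ is an admissible basis of $\cS$ together with an arbitrary basis of $R_Z$.

\begin{lemma}\label{lem:rules}
Let $\cS$ be an lc chain with center $Z$ of dimension $d$, and let $\sigma:=\sigma(\cS)$.
\begin{enumerate}
\item If $\sigma\leq1$, then $\cS$ has deficit at most $\tau+d(1-\sigma)$.
\item Suppose that $\cS$ has deficit at most $b$, that $\cS[t]$ is lc, and that $b':=b-\kappa td/(d+1)\geq0$. Then $\cS[t]$ has deficit at most $b'$.
\item Suppose that $\cS$ has deficit at most $b$. Let $\cS'$ be an lc chain obtained from $\cS$ by replacing its last member $Z_k=Z$ with $Z'\subsetneq Z$. Then $\cS'$ has deficit at most $b$.
\end{enumerate}
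\end{lemma}

\begin{proof}
(1) Set $b:=\tau+d(1-\sigma)$, and use the notation of Section~\ref{sec:standard}. Let $y\in Y$ be general and $z:=\pi(y)$, so that $Y\to Z$ is smooth at $y$. Choose coordinates
\[
u_1,\ldots,u_l,\quad z_1,\ldots,z_d,\quad y_1,\ldots,y_{n-l-d}
\]
on $U'$ at $y$, where the $z_j$ are pulled back from $X$ and restrict to coordinates on $Z$ at $z$. Order the monomials $u^\beta z^\alpha y^\gamma$ by comparing $(\beta,|\alpha|,\alpha,\gamma)$ lexicographically. Pulling back to $Y_i$ and taking the least monomial defines an exponent function on $Z_i$ at $(Z,z)$, with $\theta=(\beta,\gamma)$. These functions determine a flag $F$ refining $G$.

Let $\bs$ be adapted to $F$. Let $w$ be the monomial valuation with weights $\mu^l,\ldots,\mu$ on the $u_j$, weight $1$ on the $z_j$, and weight $0$ on the $y_j$. Its center on $X$ is $z$, and
\[
A(w)=\sum_{j=1}^l\mu^{l+1-j}A(\ord_{E_j})+d.
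\]
For $\mu\gg0$, the value of $w$ on each factor $\fa(s)$ of $\fd(\bs)$ is the weight of the least monomial of $s$. By \eqref{eq:lex}, the exponents $\beta$ contribute at least $A(w)-d$ to $w(\fd(\bs))$. By Proposition~\ref{prop:mean}, the exponents $\alpha$ contribute at least $d\sigma$. Thus
\[
w\bigl(\fd(\bs)\m_z^b\bigr)-A(w)\geq d\sigma+b-d=\tau>1.
\]
Every $f\in\cJ^-(\fd(\bs)\m_z^b)$ therefore has $w(f)>1$. Since $w(f)\leq\ord_z(f|_Z)$, we get $f\in\m_z^2+I_Z$.

(2) Let $G$, $z$, and $F$ be as in Definition~\ref{def:deficit}. Extending $G$ by the trivial filtration on $R_Z$ gives a standard filtration of $\cS[t]$. Extend $F$ by the flag on $R_Z$ defined by the least exponent at $z$. Let $(\bs,(s_j))$ be an adapted basis, and set $o_j:=\ord_zs_j$. Then $\fa(s_j)\subseteq\m_z^{o_j}+I_Z$, and Proposition~\ref{prop:mean} gives
\[
b'+\frac{t\sum_jo_j}{q_Z\dim R_Z}\geq b.
\]
Lemma~\ref{lem:sum}, applied with a non-klt place of $\fd(\bs)$ whose center is $Z$, now yields
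\[
\cJ^-\bigl(\fd(\bs)\,\fd_Z((s_j))^t\,\m_z^{b'}\bigr)
\subseteq\cJ^-\bigl(\fd(\bs)\m_z^b\bigr)+I_Z\subseteq\m_z^2+I_Z.
\]
If $Z=X$, then $I_Z=0$ and the first inclusion is immediate.

(3) The two chains have the same bases and the same $\Q$-ideals $\fd(\bs)$. Let $G'$ be a standard filtration of $\cS'$, induced by $\nu'$, and let $z\in Z'$ be general. Whitney's condition (a) holds at the general point of $Z'$ \cite{Whi65}, so there is $(z,\Pi)\in\widehat Z$ with $\Pi\supseteq T_zZ'$. By Lemma~\ref{lem:nash}, there is a flag $F$ all of whose adapted bases satisfy
\begin{equation}\label{eq:old}
\cJ^-\bigl(\fd(\bs)\m_z^b\bigr)\subseteq\m_z^2+I_{Z'}.
\end{equation}
The flag $F$ need not refine $G'$. Let $F'$ be the flag which refines $G'$ and agrees, on each graded piece of $G'$, with the flag induced by $F$. We show that \eqref{eq:old} also holds for every basis $\bs'$ adapted to $F'$.

A basis adapted to both $F$ and $G'$ splits each $R_{Z_i}$ into subspaces $R_{i,\beta}$ that represent the graded pieces of $G'$. Every step of $F$ is the direct sum of its intersections with these subspaces. For each element $s'\in R_{Z_i}$ of $\bs'$, let $s$ be its component in $R_{i,\nu'(s')}$. These components form a basis $\bs$ adapted to both $F$ and $G'$. Moreover $s'=s+h$, where $h=0$ or $\nu'(h)>\nu'(s)$.

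Let $v$ be the valuation $v_{k,\mu}$ of $\cS'$, with $\mu\gg0$. By Lemma~\ref{lem:standard}, it is a non-klt place of $\fd(\bs)$ with center $Z'$. Whenever $h\neq0$, one has $v(\fa(h))>v(\fa(s))$ and $\fa(s')\subseteq\fa(s)+\fa(h)$. Lemma~\ref{lem:sum} and \eqref{eq:old} imply
\[
\cJ^-\bigl(\fd(\bs')\m_z^b\bigr)\subseteq\cJ^-\bigl(\fd(\bs)\m_z^b\bigr)+I_{Z'}\subseteq\m_z^2+I_{Z'}.\qedhere
\]
\end{proof}

\subsection{The cutting process}

\begin{proposition}\label{prop:cutting}
There is an lc chain $\cS$, with center of dimension $d$, for which one of the following holds.
\begin{enumerate}
\item[(a)] $d\geq2$, the deficit is at most $0$, and $\kappa T(\cS)\leq n+1+\frac{d+1}{d}\tau$.
\item[(b)] $d=1$, and the deficit is at most $b$ for some $b$ with $\kappa T(\cS)+b\leq n+1+\frac32\tau$.
\end{enumerate}
In case \textup{(a)} there is a $\Q$-ideal $\fe$ of degree at most $T(\cS)$, with no non-klt center in $\cC$, such that $\cJ(\fe)\subseteq I_{x,\Pi}$ for some $d$-dimensional subspace $\Pi\subseteq T_xX$.
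\end{proposition}

\begin{proof}
We write $T$ and $\sigma$ for the invariants of the current chain, and $d$ for the dimension of its center $Z$. Note that $\kappa T\leq(n+1)\sigma$. We construct lc chains of deficit at most $b$ such that
\begin{equation}\label{eq:invariants}
b\leq\tau+d\max\{1-\sigma,0\},\qquad \kappa T\leq n+1+\frac{d+1}{d}(\tau-b).
\end{equation}
By Lemma~\ref{lem:rules}(1), any lc chain with $\sigma\leq1$ has these properties with $b=\tau+d(1-\sigma)$. We start from the chain with $k=0$.

Suppose that $d\geq2$, and set $t^*:=b(d+1)/(\kappa d)$. For an admissible basis $\bs$ of $\cS$ and a basis $\bs_k$ of $R_Z$, consider the supremum of the numbers $t$ such that $\fd(\bs)\fd_Z(\bs_k)^t$ is lc along $\cC$. It is the minimum of
\[
\frac{A(\ord_E)-\ord_E\fd(\bs)}{\ord_E\fd_Z(\bs_k)}
\]
over the divisors $E$ of a log resolution for which the center is in $\cC$ and the denominator is positive. It is $+\infty$ if there is no such $E$. The variety of bases has a finite stratification with simultaneous log resolutions, so only finitely many ratios occur. Hence there is a largest $t\in[0,t^*]$ such that $\cS[t]$ is lc, and it is rational.

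Replace $\cS$ by $\cS[t]$, and $b$ by $b-\kappa td/(d+1)$. This is allowed by Lemma~\ref{lem:rules}(2), and it preserves \eqref{eq:invariants}. If $t=t^*$, then $b=0$ and (a) holds.

If $t<t^*$, then $t$ is one of the ratios above. The corresponding $E$ is a non-klt place for an admissible basis, and its center $Z'\in\cC$ is strictly contained in $Z$. Replace the last member of the chain by $Z'$. The admissible bases of the new chain form a nonempty subset of the previous ones, so the new chain is lc. Set $d':=\dim Z'$.

If $\sigma\leq1$, reset $b:=\tau+d'(1-\sigma)$. Then \eqref{eq:invariants} holds, and for $d'=1$ we have
\[
\kappa T+b\leq(n+1)\sigma+\tau+1-\sigma\leq n+1+\tau.
\]
If $\sigma>1$, keep $b$, using Lemma~\ref{lem:rules}(3). Here $b\leq\tau$, so \eqref{eq:invariants} remains true with $d'$ in place of $d$. Since $d\geq2$, we also have
\[
\kappa T+b\leq n+1+\tfrac32(\tau-b)+b\leq n+1+\tfrac32\tau.
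\]
Thus (b) holds if $d'=1$. Otherwise we repeat the construction. It terminates because the dimension of the center drops each time.

In case (a), apply Lemma~\ref{lem:nash} to a point $(x,\Pi)\in\widehat Z$, and choose an adapted basis $\bs$. It is admissible by Lemma~\ref{lem:standard}. Then $\fe:=\fd(\bs)^{1-\varepsilon}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
Let $\cC$ consist of the subvarieties through $x$ of dimension at least $r$. Choose $\kappa$ and $\tau$ with $n+1+\frac{r+1}{r}\tau<\kappa t$. Only case (a) of Proposition~\ref{prop:cutting} can occur, and $d\geq r$. Write $\fe=\fa^{1/q}$, with $q\geq2$ and $\fa\otimes\cO_X(qtL)$ globally generated. Let $\Delta$ be $\frac1q$ times the divisor of a general section of this sheaf. Then $\cJ(X,\Delta)=\cJ(\fe)$ by \cite[Proposition~9.2.26]{Laz04}, and the theorem follows.
\end{proof}

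\section{Global generation and tangent directions}

Let $B:=K_X+mL+N$ be as in Theorem~\ref{thm:main}. We first describe the successive quotients between two multiplier ideals.

\begin{lemma}\label{lem:jumps}
Let $\fe$ and $\fc$ be $\Q$-ideals of degrees at most $t_1$ and $t_2$, where $t_1+t_2<m-1$. There are ideals
\[
\cJ(\fe)=\cI_0\supsetneq\cI_1\supsetneq\cdots\supsetneq\cI_h=\cJ(\fe\fc)
\]
with $H^1(X,\cI_j(B))=0$ for all $j$, and with the following properties. Each $\cI_{j-1}/\cI_j$ is a torsion-free sheaf on a non-klt center $W_j$ of $\fe\fc$ contained in the cosupport of $\fc$. If $W_j$ is a curve with normalization $g\colon\widetilde W_j\to W_j$, then $(\cI_{j-1}/\cI_j)(B)=g_*\cV$ for a vector bundle $\cV$ such that
\begin{equation}\label{eq:curve}
H^1\bigl(\widetilde W_j,\cV(-\Sigma)\bigr)=0\quad\text{for every divisor $\Sigma$ with $\deg\Sigma\leq1$.}
\end{equation}
\end{lemma}

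\begin{proof}
Let $\pi\colon X'\to X$ be a projective log resolution, and let $D_1$ and $D_2$ be the $\Q$-divisors on $X'$ defined by $\fe$ and $\fc$. Choose a small effective $\Q$-divisor $P$, supported on the exceptional divisors and the components of $D_1+D_2$, such that $(m-1-t_1-t_2)\pi^*L-P$ is ample. We may assume that adding $P$ changes neither $\lfloor D_1\rfloor$ nor $\lfloor D_1+D_2\rfloor$. After perturbing $P$, we may also assume that for each $\lambda\in[0,1]$ at most one component of $D_1+\lambda D_2+P$ has an integer coefficient. Set
\[
M_\lambda:=\pi^*(mL+N)-D_1-\lambda D_2-P.
\]
Then $M_\lambda-\pi^*L$ is ample. Let the $\cI_j(B)$ be the distinct sheaves among the $\pi_*\cO_{X'}(K_{X'}+\lceil M_\lambda\rceil)$. By Kawamata--Viehweg vanishing, these sheaves have no higher cohomology, and the corresponding higher direct images vanish.

At a value $\lambda$ where the sheaf changes, $\lceil M_\lambda\rceil$ drops by a single component $E$ of $D_2$. This component is a non-klt place of $\fe\fc$, since otherwise it would impose no condition on functions. Set $W_j:=\pi(E)$. The restriction sequence gives
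\[
(\cI_{j-1}/\cI_j)(B)=\pi_*\cO_E\bigl(K_E+\lceil M_\lambda\rceil|_E\bigr),
\]
which is torsion-free on $W_j$.

If $W_j$ is a curve, then $E\to W_j$ factors through $f\colon E\to\widetilde W_j$. Let $\cV$ be the direct image of the same line bundle under $f$. For $\deg\Sigma\leq1$, the divisor $\pi^*L|_E-f^*\Sigma$ is nef, so $M_\lambda|_E-f^*\Sigma$ is ample. Now \eqref{eq:curve} follows from Kawamata--Viehweg vanishing on $E$ and the Leray spectral sequence.
\end{proof}

Trivialize $\cO_X(B)$ near $x$. The conclusion of Theorem~\ref{thm:main} at $x$ is the following statement:
\begin{equation}\label{eq:goal}
\text{the image of $H^0(X,B)$ in $\cO_X/\m_x^2$ contains a unit and has dimension at least $3$.}
\end{equation}
\emph{Until the end of the proof, we assume that \eqref{eq:goal} fails.}

Call an ideal $\cI$ \emph{full} if $H^0(X,B)\to\cO_X/(\cI+\m_x^2)$ is surjective. By our assumption,
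\begin{equation}\label{eq:small}
\dim\cO_X/(\cI+\m_x^2)\leq2\quad\text{for every full ideal $\cI$.}
\end{equation}
Let $\cC$ be the set of positive-dimensional subvarieties $Z$ through $x$ such that $I_Z$ is not full. By \eqref{eq:small}, every other positive-dimensional subvariety through $x$ is a curve which is smooth at $x$. In particular $X\in\cC$, and $\cC$ is upward closed.

In Lemma~\ref{lem:jumps}, all sections of $(\cI_{j-1}/\cI_j)(B)$ lift to $\cI_{j-1}(B)$. Hence fullness passes from $\cI_{j-1}$ to $\cI_j$ whenever $W_j$ is a point or does not contain $x$.

\begin{lemma}\label{lem:full}
If $\fe$ has degree less than $m-1$ and has no non-klt center in $\cC$, then $\cJ(\fe)$ is full.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:jumps} to pass from $\cO_X$, which is full, to $\cJ(\fe)$. Suppose that $\cI_{j-1}$ is full. We only need to treat the case where $W_j$ is a curve $C$ through $x$ which is smooth at $x$ and has $I_C$ full.

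If $\cI_{j-1}$ is trivial at $x$, then $\cI_j=I_C$ near $x$, so $\cI_j$ is full. Otherwise $(\cI_{j-1}+\m_x^2)/(\cI_j+\m_x^2)$ is annihilated by $\m_x$, and is therefore a quotient of the fiber of $\cV$ at $x$. By \eqref{eq:curve}, the sections of $\cV$ span this fiber. They lift to $X$, so again $\cI_j$ is full.
\end{proof}

The next lemma excludes the curves in $\cC$. A second $\Q$-ideal, which is more singular at some other point of the curve, supplies one more unit of degree.

\begin{lemma}\label{lem:badcurve}
Let $C\in\cC$ be a curve, and let $z\neq x$ be a smooth point of $C$. There do not exist $\Q$-ideals $\fd_0$ and $\fd_1$ of degree less than $m-1$, both lc along $\cC$ and with a common non-klt place $v$ of center $C$, such that $\cJ^-(\fd_0)\not\subseteq\m_z$ and $\cJ^-(\fd_1)\subseteq\m_z$.
\end{lemma}

\begin{proof}
Suppose that they exist. Write $\fd_i=\fa_i^{1/q}$ with $q$ sufficiently divisible, and set $\fd_2:=(\fa_0+\fa_1)^{1/q}$. This $\Q$-ideal also has degree less than $m-1$, is lc along $\cC$, and has $v$ as a non-klt place. Moreover, $\cJ^-(\fd_2)\supseteq\cJ^-(\fd_0)+\cJ^-(\fd_1)$.

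For $i\in\{1,2\}$, apply Lemma~\ref{lem:jumps} with $\fe=\fd_i^{1-\varepsilon}$ and $\fc=I_C^{\varepsilon A(v)}$. The first ideal $\cJ^-(\fd_i)$ is not contained in $I_C$, while the last one is. Each $W_j$ is a point or equals $C$. Take the first $j$ with $W_j=C$, and set $\cI^{(i)}:=\cI_{j-1}$. This ideal has finite colength in $\cJ^-(\fd_i)$. It is full by Lemma~\ref{lem:full} and the observation preceding it. Since $\cI_{j-1}/\cI_j$ is torsion-free on $C$, we have $\cI_j=\cI^{(i)}\cap I_C$.

For $i=2$, it follows that $H^1\bigl(X,(\cJ^-(\fd_2)\cap I_C)(B)\bigr)=0$. Thus every section of $\bigl(\cJ^-(\fd_2)\cO_C\bigr)(B)$ lifts to $X$.

For $i=1$, set $\cF:=\cI^{(1)}\cO_C$. Then $\cF(B)=g_*\cV$, where $g\colon\widetilde C\to C$ is the normalization and $\cV$ is a line bundle satisfying \eqref{eq:curve}. The ideal $\cF$ vanishes at $z$, whereas $\cJ^-(\fd_2)$ is trivial there. So $\cF(z)\subseteq\cJ^-(\fd_2)\cO_C$, and all sections of $\cV(z)$ lift to $X$. By \eqref{eq:curve}, $H^1(\widetilde C,\cV(z-\Sigma))=0$ whenever $\deg\Sigma\leq2$.

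Let $(S,\fn)$ be the local ring of $C$ at $x$, and let $\widetilde S$ be its normalization. We have shown that the sections of $B$ whose germs on $C$ lie in $\cF_x$ span every $\widetilde S$-module quotient of $\cF_x$ of length at most $2$. Also, $H^0(X,B)$ surjects onto $S/(\cF_x+\fn^2)$, because $\cI^{(1)}$ is full.

If $C$ is smooth at $x$, then $\cF_x/(\cF_x\cap\fn^2)$ has length at most $2$. Hence $I_C$ is full, which contradicts $C\in\cC$.

Suppose that $C$ is singular at $x$. As $\cF_x$ is an invertible $\widetilde S$-module, we have $\cF_x\subseteq\fn$, and $\cF_x/\fn\cF_x$ is an $\widetilde S$-module of length $\mult_xC\geq2$. Sections of $B$ therefore span a subspace of $\cF_x/\fn\cF_x$ of dimension at least $2$. Set $p:=\dim S/(\cF_x+\fn^2)$. By \eqref{eq:small}, $p\in\{1,2\}$.

We claim that the kernel of $\cF_x/\fn\cF_x\to\fn/\fn^2$ has dimension at most $p-1$. If $p=1$, then $\cF_x=\fn$ and the claim is clear. If $p=2$, then in suitable coordinates the preimage of $\cF_x$ in $\cO_{X,x}$ is $J=(x_1^a,x_2,\ldots,x_n)$ with $a\geq2$. Since $I_C\subseteq J$, the kernel is the image of $J\cap\m_x^2=\m_xJ+(x_1^a)$, and so it is spanned by $x_1^a$. This proves the claim.

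Consequently the image of $H^0(X,B)$ in $S/\fn^2$ contains a unit and has dimension at least $p+2-(p-1)=3$. This contradicts the failure of \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\kappa$ and $\tau$ with $n+1+\frac32\tau<\kappa(n+3)$, and apply Proposition~\ref{prop:cutting} to the set $\cC$ above. Recall that $n+3\leq m-1$.

In case (a), the $\Q$-ideal $\fe$ has degree less than $m-1$, so $\cJ(\fe)$ is full by Lemma~\ref{lem:full}. But $\cJ(\fe)\subseteq I_{x,\Pi}$ with $\dim\Pi\geq2$, contrary to \eqref{eq:small}.

In case (b), the center is a curve $C\in\cC$, and $T(\cS)+b/\kappa<m-1$. Let $G$ be as in Definition~\ref{def:deficit}. Fix a basis $\bs^0$ adapted to $G$, and set $\fd_0:=\fd(\bs^0)$. For general $z\in C$, we have $\cJ^-(\fd_0)\not\subseteq\m_z$, and there is a basis $\bs$ adapted to $G$ with $\cJ^-(\fd(\bs)\m_z^b)\subseteq\m_z$.

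By Riemann--Roch, for $q\gg0$ there is a nonzero section $s\in H^0(C,qL)$ with $o:=\ord_zs\geq\kappa q$. For such $q$, the sheaf $\fa(s)\otimes\cO_X(qL)$ is globally generated. Hence
\[
\fd_1:=\fd(\bs)\,\fa(s)^{b/o}
\]
has degree less than $m-1$. By Lemma~\ref{lem:standard}, the bases $\bs^0$ and $\bs$ are admissible, and $v_{k,\mu}$ is a common non-klt place of $\fd_0$ and $\fd_1$ with center $C$ for $\mu\gg0$. Since $\fa(s)$ has finite cosupport, both $\Q$-ideals are lc along $\cC$. Finally $\fa(s)\subseteq\m_z^o+I_C$, so Lemma~\ref{lem:sum} gives
\[
\cJ^-(\fd_1)\subseteq\cJ^-\bigl(\fd(\bs)\m_z^b\bigr)+I_C\subseteq\m_z.
\]
This contradicts Lemma~\ref{lem:badcurve}.

Therefore \eqref{eq:goal} holds at every closed point $x\in X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pluri}]
Take $N=0$ and $L=K_X$ or $L=-K_X$ in Theorem~\ref{thm:main}.
\end{proof}

Theorem~\ref{thm:divisor} is available for every $r$. The restriction to two directions enters through \eqref{eq:small}, which forces the positive-dimensional centers through $x$ outside $\cC$ to be curves that are smooth at $x$. For three directions one would have to allow curves with planar singularities of arbitrary multiplicity, and our argument does not produce enough sections on them.

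\begin{question}
Does Theorem~\ref{thm:main} hold for $m=n+2$ and $m=n+3$? For $n\geq3$, is there a bound on $m$, depending only on $n$, which guarantees rank at least three at every point?
\end{question}

\end{document}
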